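\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{out}{Outline}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
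\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sq}{\mathsf q}
\newcommand{\sv}{\mathsf v}
\newcommand{\Sinf}{\Sigma^\infty_+}
\newcommand{\Oinf}{\Omega^\infty}
\newcommand{\cob}{\rightsquigarrow}

\begin{document}
\title{Poincar\'e surgery in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cobordism category of $d$-dimensional Poincar\'e duality spaces over a space of finite type, for $d\ge 7$. The homotopy fiber of its Pontryagin--Thom map is shown to admit a $d$-connected map to a delooped Grothendieck--Witt space of quadratic forms, and this range is sharp. On path components one recovers the Poincar\'e transversality theorem. In all degrees, the difference between the two spaces is assembled from explicit Thom spectra indexed by finite graphs.
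\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Pontryagin--Thom homomorphism for Poincar\'e bordism is not an isomorphism, and its failure is measured by Wall's $L$-groups. This is the Poincar\'e transversality theorem. It originates with Levitt, Quinn and Jones \cite{Levitt}, \cite{Quinn}, \cite{Jones}. Hausmann and Vogel proved it with the help of manifolds \cite{HV}, and Klein has recently given a homotopy-theoretic proof for arbitrary fundamental groups \cite[thm.~C]{Klein}.

For manifolds, the Pontryagin--Thom theorem is the path component case of a theorem about families: Galatius, Madsen, Tillmann and Weiss identified the classifying space of the cobordism category \cite{GMTW}. The present paper treats the same problem for Poincar\'e spaces. Picot has solved it for oriented surfaces \cite{Picot}, and foundations for Poincar\'e cobordism categories are laid in \cite{BHKK}. We know of no earlier determination of the higher homotopy groups in high dimensions. The answer has three parts: a Thom spectrum, the hermitian $K$-theory of quadratic forms, and a contribution from graphs.

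\subsection{Poincar\'e transversality in families}
Let $X$ be a space of finite type and let $\xi$ be a stable spherical fibration of virtual rank zero over it. Set $\nu=\Sigma^{-d}\xi$. The category $\Cob^P_d(X,\xi)$ has as objects the homotopy finite Poincar\'e spaces of dimension $d-1$ over $X$ whose Spivak fibration is identified with the pullback of $\xi$. Its morphism spaces are the moduli spaces of Poincar\'e cobordisms with the same structure. Taking normal invariants defines a map
\[
c\colon B\Cob^P_d(X,\xi)\longrightarrow \Omega^{\infty+d-1}X^\xi .
\]
Let $\mathbf F_d(X,\xi)$ be its homotopy fiber over the basepoint.

Let $\GW(X,\nu)$ be the Grothendieck--Witt spectrum of $\nu$-twisted quadratic forms on finite parametrized spectra over $X$ (see Example \ref{ex:algebraic}). By \cite[Main Theorem]{CDH2} there is a fiber sequence
\[
A(X)_{h\ZZ_2}\to \GW(X,\nu)\to L(X,\nu),
\]
in which $A(X)$ is Waldhausen's $K$-theory. If $X$ is connected with fundamental group $\pi$ and $w=w_1(\xi)$, then $\pi_iL(X,\nu)=L^h_{d+i}(\pi,w)$ \cite{WW}.

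\begin{bigthm}[Transversality in Families]\label{A}
Assume $d\ge7$. Then there is a $d$-connected map
\[
\sigma\colon \mathbf F_d(X,\xi)\longrightarrow\Omega^{\infty-1}\GW(X,\nu).
\]
\end{bigthm}

Consequently, for $0\le i<d$ there are exact sequences
\[
\pi_{i+1}B\Cob^P_d\to\pi_{d+i}(X^\xi)\to \GW_{i-1}(X,\nu)\to\pi_iB\Cob^P_d\to\pi_{d+i-1}(X^\xi).
\]

\begin{rem}
For connected $X$ one has $\GW_{-1}(X,\nu)=L^h_{d-1}(\pi,w)$, while $\pi_0B\Cob^P_d$ is the bordism group $\Omega^P_{d-1}(X,\xi)$. Thus the case $i=0$ is a transversality sequence as in \cite{HV} and \cite[thm.~C]{Klein}. Those results are not used here.
\end{rem}

\begin{ex}
The choice $X=BSG$ gives the cobordism category of oriented Poincar\'e spaces. Since $BSG$ is simply connected and rationally contractible, $A(BSG)$ is rationally $K(\ZZ)$. Hence for $0\le i<d$,
\[
\pi_i(B\Cob^{SG}_d)\otimes\QQ\;\cong\;\bigl(L_{d+i-1}(\ZZ)\oplus K_{i-1}(\ZZ)_{\ZZ_2}\bigr)\otimes\QQ ,
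\]
where $\ZZ_2$ acts by $(-1)^d$ times the usual duality.
\end{ex}

\subsection{The graph expansion}
We next describe the homotopy fiber of $\sigma$ in all degrees. A {\it graph} will be a finite graph in which every vertex has valence at least three. It may be empty or disconnected, and it may have loops and multiple edges. Automorphisms are permutations of the half-edges.

Let $\Gamma$ have $v$ vertices and $e$ edges. Define a stable spherical fibration $\nu_\Gamma$ of rank $d(e-v)$ over $\Map(\Gamma,X)$ as follows. Its fiber at $f$ is the smash product of one copy of $\nu_{f(x)}$ for each $x$ which is a vertex or the midpoint of an edge, and one copy of $\nu^{-1}_{f(x)}$ for each half-edge at each vertex $x$.

For $n\ge3$, let $C_n$ be the $n$-th Goodwillie derivative of the functor $\Sigma^\infty P_{n-2}(\mathrm{id})$ on based spaces. It is a spectrum with $\Sigma_n$-action, and by Proposition \ref{prop:vertex} its underlying spectrum is a wedge of $(n-2)!$ copies of $S^{3-n}$. For a vertex $x$, let $C_x$ be the copy of $C_n$ indexed by the half-edges at $x$. Set
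\[
T_\Gamma=\Bigl(\Map(\Gamma,X)^{\nu_\Gamma}\wedge\bigwedge_{x}C_x\Bigr)_{h\mathrm{Aut}(\Gamma)} .
\]
Then $T_\emptyset$ is the sphere spectrum, and $T_\Gamma$ has no homotopy below degree
\begin{equation}\label{eqn:bottom}
d(e-v)+3v-2e=(d-2)(e-v)+v .
\end{equation}
Since $2e\ge3v$, only finitely many graphs contribute below any given degree.

\begin{bigthm}[Graph Expansion]\label{B}
Assume $d\ge7$, and let $Z$ be any homotopy fiber of $\sigma$. Then $Z$ is connected. For every $r$, the spectrum $\Sinf\Omega Z$ has a finite filtration with the following property: there is one quotient $T_\Gamma$ for each isomorphism class of graphs for which \eqref{eqn:bottom} is less than $r$, and the remaining quotients have no homotopy below degree $r$.
\end{bigthm}

\begin{rem}
The closest earlier result is due to Berglund and Madsen \cite{BM}. They computed the stable rational cohomology of the homotopy automorphisms of the punctured manifolds $\sharp_g\,S^n\times S^n$ in terms of arithmetic groups and Kontsevich's Lie graph complex \cite{Kontsevich}. Theorem \ref{B} is integral, it holds in both parities of $d$, and it allows any $(X,\xi)$. We do not identify the attaching maps of the filtration. For $X$ a point, we expect them to give Kontsevich's differential.
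\end{rem}

\begin{bigthm}[Sharpness]\label{C}
Let $d\ge7$, let $X=B\ZZ_p$ for a sufficiently large prime $p$, and let $\xi$ be trivial. Then $\pi_d(Z)\otimes\QQ\ne0$. In particular, $\sigma$ is not $(d+1)$-connected.
\end{bigthm}

\subsection{Surgery below the middle dimension}
The geometric input is that Poincar\'e surgery below the middle dimension can be done in families.

\begin{bigthm}[Surgery in Families]\label{D}
Assume $d\ge7$ and set $m=\lfloor\frac{d-1}2\rfloor$. The objects and morphisms of $\Cob^P_d(X,\xi)$ whose maps to $X$ are $m$-connected form a subcategory, and its inclusion induces an equivalence of classifying spaces.
\end{bigthm}

\begin{rem}
Compare \cite[\S\S3--4]{GRW} for manifolds and \cite{HS} for algebraic Poincar\'e objects. Those papers construct a surgery homotopy. We use Quillen's Theorem A instead, in the manner of his resolution theorem \cite{Quillen}.
\end{rem}

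\subsection{Remarks on the approach}
We linearize a Poincar\'e space over $X$ by passing to its fiberwise suspension spectrum. This refines the visible signature of Weiss and Williams \cite{WW}. A signature functor between cobordism categories has also been announced by Bianchi, Hebestreit, Hilman, Kirstein, Kremer, Land, Nikolaus and Steimle \cite{Kirstein}.

To recover a space from its linearization, we use a version of Heuts' Goodwillie tower of the category of spaces \cite{Heuts}. The main observation is that, in the presence of Poincar\'e duality, each stage of coalgebra structure is determined by a refinement of the normal invariant (Lemma \ref{lem:key}). This produces the spectra $C_n$, which are reminiscent of the third homology of free nilpotent groups \cite{IO}. The same tower supplies the general position needed for Theorem \ref{D}, a weak form of the multiple disjunction studied in \cite{GK}. Finally, the edges of the graphs arise from homology with tensor coefficients, which is given by matchings. This last phenomenon is known for classical groups \cite{DV} and for diffeomorphism groups \cite{KRW}.

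\begin{out}
Section \ref{sec:prelim} fixes conventions. Section \ref{sec:cob} defines the cobordism categories and the map $\sigma$. Sections \ref{sec:approx} and \ref{sec:tower} describe the Poincar\'e cobordisms having a given linearization. Section \ref{sec:gp} concerns general position, and Section \ref{sec:D} proves Theorem \ref{D}. Section \ref{sec:match} computes homology with tensor coefficients. Section \ref{sec:final} proves Theorems \ref{A}, \ref{B} and \ref{C}. The appendix determines the homotopy type of $C_n$.
\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Categories are $\infty$-categories, and limits and colimits are understood accordingly. We write $\cS$ for spaces, $\Sp$ for spectra and $S$ for the sphere spectrum. A category is {\it contractible} if its classifying space is. Quillen's Theorem A says that a functor $f$ induces an equivalence of classifying spaces if all comma categories $N/f$, or all comma categories $f/N$, are contractible \cite[thm.~4.1.3.1]{HTT}.

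A space or spectrum is {\it $k$-connective} if it is $(k-1)$-connected. A map is {\it $k$-connected} if its fibers are $k$-connective. Suppose that $gf$ is $k$-connected. Then $f$ is $k$-connected if $g$ is $(k+1)$-connected, and $g$ is $k$-connected if $f$ is $(k-1)$-connected. We use these rules without comment.

Let $Y,Y'$ be space-valued functors and $F$ a spectrum-valued functor on some category. A map $Y\to Y'$ is {\it $F$-principal} if it is the fiber of a natural map $Y'\to\Oinf\Sigma F$. If $Y'=*$, we call $Y$ an {\it $F$-torsor}. A torsor may be empty.

\subsection{Cubes}
A {\it cube} of spaces will be a contravariant functor $Y$ on the subsets of $\underline n=\{1,\dots,n\}$ with $Y(\emptyset)=*$. Put $M_IY=\lim_{J\subsetneq I}Y(J)$. A map of cubes $Y\to Y'$ is {\it $c$-good} if
\begin{equation}\label{eqn:matching}
Y(I)\to Y'(I)\times_{M_IY'}M_IY
\end{equation}
is $c$-connected for each $I$. A cube $Y$ is $c$-good if $Y\to*$ is.

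\begin{lem}\label{lem:cubes}
\begin{enumerate}[(i).]
\item The $c$-good maps are closed under composition and base change, and they are $c$-connected at each vertex. If $gf$ is $0$-good and $g$ is $1$-good, then $f$ is $0$-good.
\item Let $Z_I=\bigoplus_{i\in I}Z_i$ in a stable category, with the projections as structure maps. Let $F$ be a reduced functor to spectra such that each $F(Z_I)$ is $c$-connective. Then an $F(Z_\bullet)$-principal map is $c$-good.
\item If $Y$ is $0$-good, then $\colim_{I\ne\emptyset}Y(I)$ is $(n-2)$-connected.
\end{enumerate}
\end{lem}

\begin{proof}
The map \eqref{eqn:matching} for $gf$ is the one for $f$ followed by a base change of the one for $g$. Moreover, $Y(I)\to Y'(I)$ is a composite of base changes of maps \eqref{eqn:matching}. This gives (i). In (ii), the map \eqref{eqn:matching} is principal for a cross effect of $F$, which is a retract of $F(Z_I)$. Part (iii) is the dual higher Blakers--Massey theorem \cite[thm.~2.6]{G2}, in the case that all faces containing the terminal vertex are $0$-cartesian. Its conclusion is that the cube is $(n-1)$-cocartesian.
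\end{proof}

A map of cubes over a third cube $Y''$ can be tested for goodness on fibers: for each $I$ and $y\in Y''(I)$, one restricts to the subsets of $I$ and takes fibers over $y$.

\subsection{Parametrized spectra}
Let $\Sp^X$ be the category of functors $X\to\Sp$, with the fiberwise smash product. Its unit is again written $S$. Let $\cC\subset\Sp^X$ be the stable subcategory generated by the objects $x_!S$, for $x\in X$. We call $x_!S^j$ a {\it $j$-cell}. Set
\[
H(G)=\colim_X(\nu\wedge G),\qquad B(E,G)=H(E\wedge G).
\]
There is a duality $D$ on $\cC$ characterized by $\hom(E,G)\simeq B(DE,G)$ for $G\in\Sp^X$. It takes $x_!S$ to $x_!\nu_x^{-1}$, so it takes $j$-cells to $(d-j)$-cells. The functor $H$ lowers connectivity by $d$.

\subsection{A filtration}
For an object $\epsilon\colon E\to S$ of $\Sp_{/S}$, write $V=\fib(\epsilon)$, and let $\Oinf_1E$ be the space of sections of $\epsilon$. These are exactly the $V$-torsors. The Taylor tower of $\Sinf\Oinf_1$ has $P_0=S$ and $P_1=E$, and its layers are $\Sym^iV=(V^{\wedge i})_{h\Sigma_i}$. If $V$ is $c$-connective with $c\ge1$, then the fiber of the map to $P_{a-1}$ is $ac$-connective. For split objects $S\oplus V$ this is the tower of $\Sinf\Oinf V$ \cite{AK}. The general case follows, because homogeneous functors are determined by their restrictions to split objects \cite[\S4]{G3}, \cite[\S6.1.2]{HA}, and because $\epsilon$ splits whenever $V$ is connective.

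\begin{lem}\label{lem:filtration}
Let $\Phi_s\to\dots\to\Phi_0=*$ be a tower of space-valued functors in which $\Phi_i\to\Phi_{i-1}$ is $F_i$-principal. For each $a\ge1$, the functor $\Sinf\Phi_s$ has a finite filtration whose quotients are the functors
\[
F_\alpha=\bigwedge_i\Sym^{\alpha_i}F_i,\qquad 0\le\alpha_i<a,
\]
each occurring once, together with certain error terms. Wherever all $F_i$ are $c$-connective, $c\ge1$, the error terms are $ac$-connective. The top quotient is the augmentation to $S$, which is the term $\alpha=0$.
\end{lem}

\begin{proof}
Apply the above tower to the fibers of $\Phi_s\to\Phi_{s-1}$ and take the colimit over $\Phi_{s-1}$. The result is a filtration with quotients $\Sinf\Phi_{s-1}\wedge\Sym^iF_s$ for $i<a$, and one error term. Now use induction on $s$.
\end{proof}

\section{Cobordism categories}\label{sec:cob}

\subsection{The construction}
For $E\in\cC$, the spectra of {\it quadratic} and {\it visible} forms are
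\[
\sq(E)=B(E,E)_{h\ZZ_2},\qquad \sv(E)=H\bigl((E\wedge E)^{\ZZ_2}\bigr).
\]
Here $(E\wedge E)^{\ZZ_2}$ denotes the genuine fixed points of the norm, formed fiberwise. Passing to geometric fixed points gives a fiber sequence
\[
(E\wedge E)_{h\ZZ_2}\to(E\wedge E)^{\ZZ_2}\xrightarrow{\ \gamma\ }E .
\]
Both $\sq$ and $\sv$ are Poincar\'e structures on $\cC^{\mathrm{op}}$ with bilinear part $B$, in the sense of \cite{CDH2}.

By a {\it theory} we mean a category $\cA$ with pushouts, a pushout-preserving functor $\cA\to\cC$ written $M\mapsto E_M$, and a functor $Q\colon\cA\to\Sp$ with a natural map $Q(M)\to\sv(E_M)$. Let $\cI_p$ be the poset of nonempty subintervals of $[p]$.

\begin{defn}[cf.~{\cite[\S2]{CDH2}}]
A $p$-simplex of $\Cob(\cA,Q)$ consists of
\begin{enumerate}[(i).]
\item a diagram $M\colon\cI_p\to\cA$ with $M_{I\cup J}\simeq M_I\cup_{M_{I\cap J}}M_J$ whenever $I\cap J\ne\emptyset$;
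\item a point $q\in\Oinf\lim_I\Sigma Q(M_I)$.
\end{enumerate}
Write $E_I=E_{M_I}$, and let $\phi$ be the image of $q$ in $\Oinf\lim_I\Sigma B(E_I,E_I)$. We require
\begin{equation}\label{eqn:duality}
\mathrm{nat}(E,G)\to\lim_I\Sigma B(E_I,G_I),\qquad g\mapsto(1\wedge g)\phi,
\end{equation}
to be an equivalence for every diagram $G\colon\cI_p\to\Sp^X$.
\end{defn}

All of these data and conditions are determined on the intervals having at most two elements. The duality condition is preserved by the simplicial operators \cite[\S2]{CDH2}. Hence $\Cob(\cA,Q)$ is a Segal space, which we regard as a category. An object is a pair $(N,q_N)$ with $q_N\in\Oinf\Sigma Q(N)$. A morphism $W\colon N\cob N'$ is a cospan $N\to W\leftarrow N'$ together with a path from $q_N$ to $q_{N'}$ in $\Oinf\Sigma Q(W)$. With $E_{\partial W}=E_N\oplus E_{N'}$, the duality conditions are
\[
\hom(E_N,G)\simeq\Sigma B(E_N,G),\qquad\hom(E_W/E_{\partial W},G)\simeq B(E_W,G).
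\]
They imply $E_W/E_{N'}\simeq D(E_W/E_N)$. Reversing intervals identifies $\Cob(\cA,Q)$ with its opposite.

\begin{ex}\label{ex:algebraic}
The categories $\Cob^{\sq}=\Cob(\cC,\sq)$ and $\Cob^{\sv}=\Cob(\cC,\sv)$ are algebraic cobordism categories as in \cite{CDH2}. We let $\GW(X,\nu)=\GW(\cC^{\mathrm{op}},\sq)$, so that $B\Cob^{\sq}=\Omega^{\infty-1}\GW(X,\nu)$ \cite[\S4]{CDH2}.
\end{ex}

\begin{ex}
Let $\cA$ be the category of homotopy finite spaces over $X$. Let $E_M$ be the fiberwise suspension spectrum of $M_+$, and let $Q(M)=H(E_M)=\Sigma^{-d}M^\xi$. The diagonal gives a map $Q(M)\to\sv(E_M)$. We define
\[
\cP=\Cob^P_d(X,\xi)\subset\Cob(\cA,Q)
\]
by requiring that the Hurewicz images of $q$ make each object a Poincar\'e space and each morphism $(W,N\amalg N')$ a Poincar\'e pair in the sense of \cite{WallPD}. Such spaces satisfy duality with coefficients in parametrized spectra \cite{Kdual}, \cite{BHKK}. Conversely, a morphism of $\Cob(\cA,Q)$ between objects of $\cP$ lies in $\cP$ if $W\to X$ is $2$-connected, since every local system of abelian groups on $W$ then comes from $X$.
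\end{ex}

\subsection{The linear cobordism category}
For $\epsilon\colon E\to S$ in $\Sp_{/S}$, let $\Lambda(E)$ be the equalizer of $\gamma$ and the composite
\[
(E\wedge E)^{\ZZ_2}\to E\wedge E\xrightarrow{1\wedge\epsilon}E .
\]
The unit of $S^{\ZZ_2}$ defines a map $S\to\Lambda(S)$. Set $Q_2(E)=\Lambda(E)\times_{\Lambda(S)}S$. Since $\Oinf_1$ is corepresented by $S$, the identity of $Q_2(S)=S$ determines a natural map $\Sinf\Oinf_1E\to Q_2(E)$.

\begin{lem}\label{lem:Q2}
This map exhibits $Q_2$ as $P_2(\Sinf\Oinf_1)$.
\end{lem}

\begin{proof}
The functor $Q_2$ is $2$-excisive, so it suffices to consider split objects $E=S\oplus V$. Then $(E\wedge E)^{\ZZ_2}=S^{\ZZ_2}\oplus V\oplus(V\wedge V)^{\ZZ_2}$, and $1\wedge\epsilon$ maps the middle summand identically to $V\subset E$. So $Q_2(E)=S\oplus(V\wedge V)^{\ZZ_2}$, and the reduced part of our map is the diagonal $\Sigma^\infty\Oinf V\to(V\wedge V)^{\ZZ_2}$. Its composite with $\gamma$ is the counit, and its second cross effect is a smash product of two counits. It is therefore an equivalence on the first two layers.
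\end{proof}

Applying these functors fiberwise, we define the {\it linear cobordism category}
\[
\cL=\Cob(\cC_{/S},HQ_2).
\]
For a space $M$, the unit $M\to\Oinf_1\Sinf M$ induces a map $\Sinf M\to Q_2(\Sinf M)$ which lifts the diagonal. We obtain functors
\[
\cP\to\cL\to\Oinf\Sigma H(S)=\Omega^{\infty+d-1}X^\xi,
\]
whose composite is $c$. We call the first one {\it linearization}.

\begin{lem}\label{lem:visible}
The forgetful functor $\Cob(\cC_{/S},H\Lambda)\to\Cob^{\sv}$ is an equivalence. Hence
\[
\cL\simeq\Cob^{\sv}\times_{\Oinf\Sigma H\Lambda(S)}\Oinf\Sigma H(S).
\]
\end{lem}

\begin{proof}
A lift of a $p$-simplex $(E,q)$ consists of a map $\epsilon$ from $E$ to the constant diagram $S$ and a path from $(1\wedge\epsilon)\phi$ to $\gamma q$. The space of these is contractible by \eqref{eqn:duality}. The second assertion follows from the definition of $Q_2$.
\end{proof}

\subsection{Algebraic surgery}
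Let $N\in\Cob^{\sv}$. A cobordism $W\colon N\cob N'$ determines a map $E_N\to Z=E_W/E_{N'}$ and a nullhomotopy of the image of $q_N$ in $\Oinf\Sigma\sv(Z)$. The {\it surgery equivalence} \cite[\S2.4]{CDH2} identifies $(N/\Cob^{\sv})^{\mathrm{op}}$ with the category of all such pairs, naturally in $X$. By duality, a map $E_N\to Z$ is the same as a map $E_N\to K$, where $Z=D(K/E_N)$ and $K=E_W$. Thus $N/\Cob^{\sv}\to E_N/\cC$ is the right fibration whose fiber over $K$ is the space of these nullhomotopies.

\begin{rem}
On spaces of objects, this is \cite[prop.~2.4.3]{CDH2}. To deduce the statement for categories, one only needs to know that $W\mapsto E_W$ is a right fibration. Given $K\to E_W$ under $E_N$, a factorization of $W$ through $K$ consists of a map $K'\to E_W$ under $E_{N'}$ and a nullhomotopy of the form in $B(E_W/K',E_W/K)$. The duality condition is that the resulting map $D(E_W/K)\to K'/E_{N'}$ over $E_W/E_{N'}$ be an equivalence. This is a contractible choice.
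\end{rem}

\begin{prop}\label{prop:surgery}
For $N\in\cL$, the functor $W\mapsto E_W$ is a right fibration from $N/\cL$ to $E_N/\cC_{/S}$. Its fiber $\Th(K)$ over $K$ is naturally a $\sq(D(K/E_N))$-torsor.
\end{prop}

\begin{proof}
By Lemma \ref{lem:visible}, $\cL\to\Cob^{\sv}$ is a base change of a map of spaces, so $N/\cL\simeq N/\Cob^{\sv}$. We therefore have a map of right fibrations over $E_N/\cC$. Over $K$, it takes a nullhomotopy of $q_N$ in $\Sigma\sv(Z)$ to an extension of $\epsilon$ over $K$. The duality $\hom(K/E_N,S)\simeq H(Z)$ identifies such extensions with nullhomotopies of $\gamma q_N$ in $\Sigma H(Z)$. By the proof of Lemma \ref{lem:visible}, our map is then induced by $\gamma\colon\sv(Z)\to H(Z)$, whose fiber is $\sq(Z)$.
\end{proof}

The next result is a form of Weiss and Williams' calculation of the difference between visible and quadratic $L$-theory \cite{WW}. We give a direct proof.

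\begin{prop}\label{prop:quadratic}
The fiber of $B\cL\to\Omega^{\infty+d-1}X^\xi$ is equivalent to $B\Cob^{\sq}$.
\end{prop}

\begin{proof}
Realization commutes with base change along a map of spaces. By Lemma \ref{lem:visible}, the fiber in question is therefore that of $B\Cob^{\sv}\to\Oinf\Sigma H\Lambda(S)$.

When $\epsilon=0$ we have $H\Lambda(E)=\sq(E)$. So a lift of a simplex along $g\colon\Cob^{\sq}\to\Cob^{\sv}$ is a nullhomotopy of its map $\epsilon$. An object $W\colon N\cob N'$ of $N/g$ thus determines a map $Z=E_W/E_{N'}\to S$ under $E_N$, and a nullhomotopy of $q_N$ in $\Sigma H\Lambda(Z)$. We claim that this identifies $(N/g)^{\mathrm{op}}$ with the category of such data.

Both categories are left fibrations over $E_N/\cC_{/S}$. Indeed, a map $Z\to Z_1$ determines a unique factorization of $W$ in $\Cob^{\sv}$, whose second part $W_2$ has $E_{W_2}/E_{N'}=\fib(Z\to Z_1)$. A nullhomotopy of $\epsilon$ on $W_2$ relative to $N'$ is then the same as an extension of $Z\to S$ over $Z_1$. Next fix $Z\to S$. This determines $\epsilon$ on $W$. The remaining data are a nullhomotopy of $q_N$ in $\Sigma\sv(Z)$, and a path from $(1\wedge\epsilon)\phi$ to $\gamma q$ on $W$ extending the given one on $N$. The map of cospans
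\[
(E_N\to E_W\leftarrow E_{N'})\longrightarrow(E_N\to Z\leftarrow0)
\]
is an equivalence on $\lim\Sigma H$. So such a path is exactly a lift of the nullhomotopy to $\Sigma H\Lambda(Z)$. This proves the claim.

The category $E_N/\cC_{/S}$ is filtered with colimit $S$, and $H\Lambda$ preserves filtered colimits. Hence $B(N/g)$ is the space of nullhomotopies of $q_N$ in $\Sigma H\Lambda(S)$, naturally in $N$. Since $B\Cob^{\sq}=\colim_NB(N/g)$, the result follows.
\end{proof}

\begin{defn}
The map $\sigma\colon\mathbf F_d(X,\xi)\to B\Cob^{\sq}$ is the map of fibers induced by $B\cP\to B\cL$.
\end{defn}

In particular, each homotopy fiber of $\sigma$ is a homotopy fiber of $B\cP\to B\cL$.

\section{Approximations to the category of spaces}\label{sec:approx}

The construction in this section is an unbased variant of the tower in \cite{Heuts}. We give it in full, since we need the square \eqref{eqn:square}.

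We use Goodwillie calculus for functors to spectra from a category with finite colimits and a terminal object \cite[\S6.1.1]{HA}. The approximations $P_r$ commute with precomposition by functors which preserve pushouts and the terminal object.

Let $\cA_1\subset\Sp_{/S}$ consist of the objects with $V$ bounded below, and let $j\colon\cS\to\cA_1$ be $\Sinf$. For a category over $\cA_1$ we continue to write $E$ and $V$ for the composite functors. A functor $F$ has {\it order $r$} if there is a constant $c$ such that $F(M)$ is $(rk-c)$-connective whenever $V(M)$ is $k$-connective and $k\ge2$. In this case $P_{r-1}F=0$, because each application of Goodwillie's construction $T_{r-1}$ raises $k$ by one and loses $r-1$ in connectivity (cf.~\cite[prop.~1.6]{G3}). A {\it monomial} of degree $r$ is a functor $(C\wedge V^{\wedge r})_{h\Sigma_r}$, where the {\it coefficient} $C$ is bounded below.

\begin{prop}\label{prop:approx}
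There is a tower $\cdots\to\cA_2\to\cA_1$ of categories with finite colimits, whose functors are conservative and preserve finite colimits. There are compatible lifts $j\colon\cS\to\cA_n$ which preserve the terminal object and have right adjoints $R_n$. Setting $R_0=*$, the following hold.
\begin{enumerate}[(i).]
\item The map $R_n\to R_{n-1}$ of functors on $\cA_n$ is $\Sigma^{-1}K_n$-principal. Here $K_n$ is a monomial of degree $n$ with $(2-n)$-connective coefficient $k_n$.
\item The counit $\Sinf R_n\to E$ is a $P_n$-equivalence.
\item The fiber of the counit is $(n+1)(k-1)$-connective if $V$ is $k$-connective, $k\ge2$. For $r>n$, the $r$-th layer of $\Sinf R_n$ is a monomial with $(2-r)$-connective coefficient.
\item For $n\ge2$, define functors on $\cA_{n-1}$ by
\[
Q_n=P_n(\Sinf R_{n-1}),\qquad Q_n^+=P_{n+1}(\Sinf R_{n-1}).
\]
Then $\cA_n$ is the category of pairs $(M,s)$, where $M\in\cA_{n-1}$ and $s$ is a section of the projection $\pi\colon Q_n(M)\to E(M)$. The diagonal maps induce a cartesian square of functors on $\cA_n$:
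\begin{equation}\label{eqn:square}
\xymatrix{
Q_{n+1}\ar[r]\ar[d]&Q_n^+\ar[d]\\
E\wedge E\ar[r]^{1\wedge s}&E\wedge Q_n .
}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
For $n=1$ we have $R_1=\Oinf_1$, and (i) and (ii) hold with $K_1=\Sigma V$.

\smallskip\noindent{\it Step 1.} Suppose that (i) and (ii) hold through stage $n$. We prove (iii). Apply Lemma \ref{lem:filtration} with $F_i=\Sigma^{-1}K_i$ and $a$ large. The term $F_\alpha$ is a monomial of degree $w=\sum i\alpha_i$, and its coefficient is $(\sum\alpha_i-w)$-connective. The error terms are $ak$-connective. The fiber of $\Sinf R_n\to P_n(\Sinf R_n)$ is therefore filtered by the error terms and the $F_\alpha$ with $w>n$. This gives the connectivity estimate. Likewise the $r$-th layer $F$ is a finite extension of the $F_\alpha$ with $w=r$. For $r>n$ these have $\sum\alpha_i\ge2$, which gives the estimate for the coefficient.

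It remains to see that $F$ is a monomial. The functor $Fj$ on spaces is homogeneous and preserves filtered colimits. By \cite[\S\S4--5]{G3} it has the form $F'j$ for a monomial $F'$. The counit gives natural maps
\[
F(M)\leftarrow F(jR_nM)\simeq F'(jR_nM)\to F'(M).
\]
The fiber of $V(jR_nM)\to V(M)$ has order $2$. Since $F$ and $F'$ are finite extensions of monomials of degree $r$, the fibers of both maps have order $r+1$. Applying $P_r$ shows that $F\simeq F'$.

\smallskip\noindent{\it Step 2.} Suppose that stage $n-1$ is complete. Then $K_n:=\fib(\pi)$ is the $n$-th layer of $\Sinf R_{n-1}$, which has the required form by (iii). Define $\cA_n$ as in (iv). The space of maps $(M,s)\to(M',s')$ is the fiber of
\[
\Map(M,M')\to\Map(E(M),K_n(M')),\qquad f\mapsto Q_n(f)s-s'E(f).
\]
As $E$ preserves finite colimits, the forgetful functor creates them. We equip $jY$ with the section
\[
\Sinf Y\to\Sinf R_{n-1}jY\to Q_n(jY).
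\]
The formula for mapping spaces shows that $j*$ is terminal, and that $R_n=\Map(j*,-)$ is right adjoint to $j$. It also shows that $R_n(M,s)$ is the fiber of
\[
\kappa=(1-s\pi)\iota\colon R_{n-1}M\to\Oinf K_n(M),
\]
where $\iota\colon R_{n-1}\to\Oinf Q_n$ is the canonical map. This proves (i).

\smallskip\noindent{\it Step 3.} On $R_n$ we have a preferred homotopy $\iota\simeq s\pi\iota$. It gives a commutative square
\begin{equation}\label{eqn:presquare}
\xymatrix{
\Sinf R_n\ar[r]\ar[d]_{\pi\iota\wedge\pi\iota}&\Sinf R_{n-1}\ar[d]^{\pi\iota\wedge\iota}\\
E\wedge E\ar[r]^{1\wedge s}&E\wedge Q_n .
}
\end{equation}
The map of horizontal cofibers is the composite
\[
\mathrm{cofib}(\Sinf R_n\to\Sinf R_{n-1})\to\Sinf R_{n-1}\wedge K_n\to E\wedge K_n .
\]
The first map is induced by $y\mapsto y\wedge\kappa(y)$. Over each point of $R_{n-1}$ it comes from the approximation $P_1$ to the suspension spectrum of a $\Sigma^{-1}K_n$-torsor, so its fiber has order $2n$. The fiber of the second map has order $2n$ by (iii). Since $2n\ge n+2$, the square becomes cartesian on applying $P_{n+1}$. Its lower row is already $(n+1)$-excisive, so we obtain \eqref{eqn:square}.

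Finally, apply $P_n$ to \eqref{eqn:presquare}. As $P_n(E\wedge K_n)=K_n$, we find that $P_n(\Sinf R_n)$ is the fiber of $1-s\pi\colon Q_n\to K_n$. The map $\pi$ identifies this fiber with $E$, which proves (ii).
\end{proof}

\begin{cor}\label{cor:spaces}
The functor $j\colon\cS\to\lim_n\cA_n$ induces an equivalence on $\Map(Y',Y)$ whenever $Y$ is simply connected. The objects with $2$-connective $V$ are exactly the images of the simply connected spaces.
\end{cor}

\begin{proof}
The right adjoint is $R=\lim R_n$. If $V(M)$ is $2$-connective, then $RM$ is simply connected by (i), and $\Sinf RM\to E(M)$ is an equivalence by (i) and (iii). So the counit is an equivalence at $M$. It follows that for simply connected $Y$ the unit $Y\to RjY$ is a homology equivalence of simply connected spaces.
\end{proof}

The functor $R_nj$ is $n$-excisive. For $k$-connective $Y$ with $k\ge2$, the map $Y\to R_njY$ is $((n+1)(k-1)+1)$-connected. Hence $R_nj=P_n(\mathrm{id})$. In particular, the fiber of $Q^+_n\to Q_n$ is the monomial whose coefficient is the spectrum $C_{n+1}$ of the introduction.

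\section{Poincar\'e cobordisms with a given linearization}\label{sec:tower}

For $n\ge2$, consider the functors $M\colon X\to\cA_{n-1}$ with $E_M\in\cC$. Let $\cT_n$ and $\cT_n^+$ be the cobordism categories of the theories given by $HQ_n$ and $HQ_n^+$ on this category. By Lemma \ref{lem:Q2}, $\cT_2=\cL$. The functors $j$ map $\cP$ compatibly to the tower
\[
\cdots\to\cT_{n+1}\to\cT_n^+\to\cT_n\to\cdots\to\cT_2=\cL .
\]

\begin{lem}\label{lem:key}
The functor $\cT_{n+1}\to\cT_n^+$ is an equivalence.
\end{lem}

\begin{proof}
Fix a $p$-simplex $(M,q)$ of $\cT^+_n$. Let $\psi$ be the image of $q$ in the space $\Oinf\lim_I\Sigma B(E_I,Q_n(M_I))$, so that $(1\wedge\pi)\psi=\phi$. A lift of the simplex consists of a section $s$ of $\pi$ over $\cI_p\times X$ and a lift of $q$ to $Q_{n+1}$. By \eqref{eqn:square}, the latter is a lift of $\psi$ along $1\wedge s$. Since $\pi s=1$, this amounts to a path from $(1\wedge s)\phi$ to $\psi$ in the fiber of $1\wedge\pi$ over $\phi$. By \eqref{eqn:duality}, applied to the diagrams $Q_n(M)$ and $E$, the assignment $s\mapsto(1\wedge s)\phi$ is an equivalence from the space of sections to that fiber. Hence the space of lifts is contractible.
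\end{proof}

For $n\ge3$ and $V\in\Sp^X$, set
\[
F_n(V)=H\bigl((C_n\wedge V^{\wedge n})_{h\Sigma_n}\bigr).
\]
By Proposition \ref{prop:vertex},
\begin{equation}\label{eqn:conn}
V\text{ is $k$-connective}\ \Longrightarrow\ F_n(V)\text{ is $(n(k-1)+3-d)$-connective.}
\end{equation}

Let $\cD\to\cP^{\mathrm{op}}\times\cP$ be the left fibration classified by $(N,N')\mapsto\cL(N,N')$. An object of $\cD$ is a linear cobordism $W$ between two Poincar\'e spaces. A morphism glues Poincar\'e cobordisms to the two ends. Then $V_W=\fib(E_W\to S)$ is a covariant functor on $\cD$. Let $\Phi_n(W)$ be the fiber of $\cT_n(N,N')\to\cL(N,N')$ over $W$, and let $\Phi=\lim_n\Phi_n$. These are functors on $\cD$, and $\Phi_2=*$.

\begin{thm}\label{thm:tower}
\begin{enumerate}[(i).]
\item For $n\ge3$, the map $\Phi_n\to\Phi_{n-1}$ is $F_n(V_W)$-principal.
\item If $V_W$ is $2$-connective, then $\Phi(W)$ is the space of lifts of $W$ to a Poincar\'e cobordism $N\cob N'$ whose map to $X$ is $2$-connected.
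\end{enumerate}
\end{thm}

\begin{proof}
(i). By Lemma \ref{lem:key} we may replace $\cT_n$ by $\cT^+_{n-1}$. There is a fiber sequence $HQ^+_{n-1}\to HQ_{n-1}\to\Sigma F_n(V)$. A morphism $N\cob N'$ of $\cT_{n-1}$ over $W$ thus determines a path in $\Oinf\Sigma^2F_n(V_W)$. Its endpoints have preferred nullhomotopies, because $N$ and $N'$ are objects of $\cT^+_{n-1}$. We obtain a point of $\Oinf\Sigma F_n(V_W)$, and the lifts of the morphism are the nullhomotopies of this point.

To see that the construction is natural on $\cD$, perform it on simplices. A $p$-simplex $W_0\to\cdots\to W_p$ of $\cD$ is a $(2p+1)$-simplex of $\cL$ whose first and last $p$-dimensional faces are lifted to $\cP$. The limit of $\Sigma^2F_n(V)$ over $\cI_{2p+1}$, taken relative to these two faces, is $\lim_{i\in[p]}\Sigma F_n(V_{W_i})$, naturally in $[p]$.

(ii). The map $Q_{n+1}\to Q_n$ factors through $P_n(\Sinf R_n)=E$. So $\lim_nHQ_n=H(E)$. By Corollary \ref{cor:spaces}, applied fiberwise, a point of $\Phi(W)$ is therefore a lift of $W$ consisting of a cospan of spaces $N\to M\leftarrow N'$ over $X$ and a path from $q_N$ to $q_{N'}$ in $\Oinf\Sigma H(E_M)$, where $M\to X$ has simply connected fibers. The fundamental groups of $M$ are those of $X$, so they are finitely presented. Since $E_M\in\cC$, the chain complexes of the universal covers are equivalent to finite free complexes. Hence $M$ is homotopy finite \cite{WallFin}. It satisfies duality for all local systems, as these come from $X$.
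\end{proof}

\section{General position}\label{sec:gp}

In this section and the next, $\cK$ denotes either $\cP$ or $\cL$. Statements about connectivity and cells refer to the underlying spaces or parametrized spectra. When $\cK=\cL$, a map to $X$ means the map $\epsilon$ to $S$.

Fix $N\in\cK$. For $U,W\in N/\cK$, write $\Emb(U,W)$ for the space of morphisms in $N/\cK$. A point of it is a decomposition of $W$ into $U$ and a complement. Write $\Map(U,W)$ for the space of maps of underlying objects under $N$ and over $X$. Let $N_U$ denote the target of $U$.

A {\it $j$-system} is a covariant functor $I\mapsto U_I$ from subsets of $\underline n$ to $N/\cK$ with the following properties:
\begin{enumerate}[(i).]
\item $U_\emptyset$ is the identity of $N$, and the underlying object of $U_I$ is the coproduct under $N$ of the $U_i$, $i\in I$;
\item each $U_i$ is obtained from $N$ by attaching finitely many cells of dimension $\le j$;
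\item each map $N_{U_I}\to U_I$ is $2$-connected.
\end{enumerate}

\begin{prop}\label{prop:gp}
Assume $d\ge5$ and $2j<d$. Let $U_\bullet$ be a $j$-system.
\begin{enumerate}[(i).]
\item For every $W\in N/\cK$, the map $\Emb(U_\bullet,W)\to\Map(U_\bullet,W)$ is $0$-good.
\item If $g\colon W'\to W$ is a $j$-connected morphism of $N/\cK$, then the map $\Emb(U_\bullet,W')\to\Emb(U_\bullet,W)$ is $0$-good.
\end{enumerate}
\end{prop}

\begin{proof}
For a map $f\colon U_{\underline n}\to W$, let $\Emb_f$ be the cube of fibers of the map in (i) over $f$. As faces of $j$-systems containing $\emptyset$ are $j$-systems, it suffices for (i) to show that $\Emb_f$ is $0$-good. In (ii), the maps $\Map(U_i,W')\to\Map(U_i,W)$ are $0$-connected, so $\Map(U_\bullet,W')\to\Map(U_\bullet,W)$ is $0$-good. It therefore suffices to show that $\Emb_{f'}\to\Emb_{gf'}$ is $0$-good for each $f'\colon U_{\underline n}\to W'$.

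Set $Z_I=D(E_{U_I}/E_N)=E_{U_I}/E_{N_{U_I}}$. This is $\bigoplus_{i\in I}Z_i$, and it is $(d-j)$-connective.

\smallskip\noindent{\it The linear case.} By Proposition \ref{prop:surgery}, $\Emb_f(I)$ is a path space of $\Th(E_{U_I})$. So $\Emb_f$ is a torsor for $\Sigma^{-1}\sq(Z_\bullet)$, which is $(d-2j-1)$-connective. It is $0$-good by Lemma \ref{lem:cubes}(ii). The map $\Emb_{f'}\to\Emb_{gf'}$ is an equivalence, because $W\mapsto E_W$ is a right fibration.

\smallskip\noindent{\it The Poincar\'e case.} Use $f$ to regard the $U_I$ as cobordisms over $W$, and replace the base $X$ by $W$. Then $\Emb_f$ becomes $\Emb(U_\bullet,W)$. Let $L_f$ be the corresponding cube in the linear category over $W$. We claim that $\Emb_f\to L_f$ is $1$-good.

A point of $L_f(I)$ is a linear complement $C$ of $U_I$ in $W$. Over the present base $V_W=0$, so $\Phi(W)=*$ and $V_C=\Sigma^{-1}Z_I$, naturally in $I$ and $C$. For a Poincar\'e cobordism $\bar C$ lifting $C$, the map $\bar C\to U_I\cup\bar C$ is $2$-connected. Hence $\bar C$ is $2$-connected over $W$ if and only if $U_I\cup\bar C$ is. By Theorem \ref{thm:tower}(ii), the fiber of $\Emb_f(I)\to L_f(I)$ over $C$ is the fiber of $\Phi(C)\to\Phi(W)$, which is $\Phi(C)$. So $\Emb_f\to L_f$ is the limit of a tower of $F_r(\Sigma^{-1}Z_\bullet)$-principal maps, $r\ge3$. By \eqref{eqn:conn}, the connectivities of these spectra tend to infinity and are at least
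\[
3(d-j-2)+3-d\ \ge\ \tfrac{d-3}2\ \ge\ 1 .
\]
The claim follows from Lemma \ref{lem:cubes}. Together with the linear case it proves (i).

For (ii), pushing forward along $g$ gives a map $L_{f'}\to L_{gf'}$. It is a map of torsors over
\[
\Sigma^{-1}\sq_{W'}(Z_\bullet)\to\Sigma^{-1}\sq_W(g_!Z_\bullet),
\]
where the subscripts indicate the base. The source is $0$-connective. If $2j<d-1$, the target is $1$-connective. If $2j=d-1$, then $g$ is $1$-connected, so the map is onto on $\pi_0$. In either case its fiber is $0$-connective, and $L_{f'}\to L_{gf'}$ is $0$-good. Thus $\Emb_{f'}\to L_{gf'}$ is $0$-good while $\Emb_{gf'}\to L_{gf'}$ is $1$-good. Lemma \ref{lem:cubes}(i) finishes the proof.
\end{proof}

From now on, $d\ge7$ and $m=\lfloor\frac{d-1}2\rfloor$. We call $U\in N/\cK$ {\it thin} if $N_U\to U$ is $m$-connected. Let $Y$ be either an object of $N/\cK$ or the symbol $X$. We write $N/\cK/Y$ for the category of objects of $N/\cK$ over $Y$, with the convention $N/\cK/X=N/\cK$.

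\begin{prop}\label{prop:contractible}
Let $j\le m$, and suppose that $N\to Y$ is $(j-1)$-connected. Let $\cJ\subset N/\cK/Y$ be a full subcategory. Assume that every object of $\cJ$ is $j$-connected over $Y$, and that $\cJ$ contains every thin object with this property. Then $\cJ$ is contractible.
\end{prop}

\begin{proof}
When $\cK=\cP$ we may assume $j\ge0$, since otherwise $\cJ$ has an initial object. As $Y$ is of finite type, we can attach finitely many $j$-cells to $N$ so as to obtain a $j$-connected map $K\to Y$. For each $n$ we construct a thin $j$-system with $U_i\simeq K$ for all $i$.

If $\cK=\cL$, let $K_I$ be the $I$-fold coproduct of $K$ under $N$. The space $\Th(K_{\underline n})$ is a torsor for a connective spectrum, so it has a point. Restricting it to the $K_I$ gives the system.

If $\cK=\cP$, take one handle $D^j\times D^{d-j}$ for each cell of $K$, and map it to $X$ through that cell. A trivialization of $\xi$ gives the handles normal invariants. The union $A$ of their attaching regions is a morphism from $\emptyset$ in $\Cob^P_{d-1}(X,\xi)$, and so is $N$. Apply Proposition \ref{prop:gp}(i) in dimension $d-1$, with $n=1$, to the $(j-1)$-system $A$. It shows that the attaching map underlies an embedding of $A$ in $N$, compatibly with normal invariants. Now choose $n$ disjoint disks in the interior of $D^{d-j}$. They determine $n$ parallel copies of the handles, with disjoint attaching regions. Let $U_I$ be the trace of the surgeries on the copies indexed by $I$. For $I\subset J$, the complement of $U_I$ in $U_J$ is the trace of the remaining surgeries. All of these spaces can be realized as subspaces of $U_{\underline n}$, so we obtain a functor.

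In both cases $N_{U_I}\to U_I$ is $(d-j-1)$-connected, so $U_I$ is thin. By Proposition \ref{prop:gp}(i), we can lift the system to $N/\cK/Y$ so that each $U_i\to Y$ is the chosen map. For $i\in I$, the map $U_i\to U_I$ is $(j-1)$-connected. So $U_I\to Y$ is $j$-connected, and $U_I\in\cJ$, when $I\ne\emptyset$.

For $U'\in\cJ$, let $\Emb_Y(U_\bullet,U')$ be the cube of mapping spaces in $N/\cK/Y$. It is $0$-good. If $Y$ is a cobordism, this follows from Proposition \ref{prop:gp}(ii) by passing to a fiber. If $Y=X$, it follows from Proposition \ref{prop:gp}(i), since $\Map(K,U')$ is nonempty. By Lemma \ref{lem:cubes}(iii), the map
\[
\colim_{U'\in\cJ}\ \colim_{I\ne\emptyset}\ \Emb_Y(U_I,U')\longrightarrow B\cJ
\]
is $(n-1)$-connected. Its source is contractible, as one sees by interchanging the colimits. Since $n$ is arbitrary, $\cJ$ is contractible.
\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:D}

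Let $\cK_k\subset\cK$ be the subcategory of objects and morphisms which are $k$-connected over $X$. We prove the following statement, which contains Theorem \ref{D}.

\begin{thm}\label{thm:connected}
The map $B\cK_m\to B\cK$ is an equivalence for $\cK=\cP$ and for $\cK=\cL$.
\end{thm}

We first record some properties of thin cobordisms. Let $U$ be thin and let $W=U\cup C$. Then $C\to W$ is $m$-connected. Consequently:
\begin{enumerate}[(a).]
\item Composites of thin cobordisms are thin.
\item For $k\le m$, $U$ is $k$-connected over $X$ if and only if $N_U$ is, and $W$ is $k$-connected over $X$ if and only if $C$ is.
\item A morphism $C'\to C$ of $N_U/\cK$ is $k$-connected if and only if $U\cup C'\to U\cup C$ is. In particular, $N_U\to C$ is $k$-connected if and only if $U\to W$ is.
\end{enumerate}
For spaces, (c) follows from excision and the relative Hurewicz theorem, since $m\ge2$.

\subsection{Categories of skeleta}
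Let $\Sk_k(Y)\subset N/\cK/Y$ be the full subcategory of thin objects which are $k$-connected over $Y$. Let $\Sk'_k(Y)$ have the same objects, but only the $k$-connected morphisms. Both contain $\Sk_{k+1}(Y)$ as a full subcategory.

\begin{lem}\label{lem:skeleta}
Let $k<m$. Then $\Sk'_k(Y)$ is contractible, and so is every full subcategory of $\Sk_k(Y)$ which contains $\Sk_{k+1}(Y)$.
\end{lem}

\begin{proof}
Let $U\in\Sk_k(Y)$. Every morphism from $U$ to an object of $\Sk_{k+1}(Y)$ is $k$-connected. So the comma category $U/\Sk_{k+1}(Y)$ is the same for all the inclusions under consideration. Let $Y^\circ$ be the complement of $U$ in $Y$, or $X$ if $Y=X$. The comma category is a full subcategory of $N_U/\cK/Y^\circ$. By (a)--(c), it satisfies the hypotheses of Proposition \ref{prop:contractible} with $j=k+1$. By Quillen's Theorem A, all the categories in the statement have the same classifying space as $\Sk_{k+1}(Y)$.

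In particular, $B\Sk_k(Y)$ is independent of $k\le m$. For $k$ so small that $N\to Y$ is $k$-connected, the identity of $N$ is an initial object.
\end{proof}

For any $N\in\cK$, let $\cJ_k(N)\subset N/\cK$ be the following subcategory. Its objects are the $W$ for which $W$ and $N_W$ are $k$-connected over $X$. Its morphisms are those whose complements lie in $\cK_k$. If $N\in\cK_k$, then $\cJ_k(N)=N/\cK_k$.

\begin{lem}\label{lem:J}
For every $N$ and every $k\le m$, the category $\cJ_k(N)$ is contractible.
\end{lem}

\begin{proof}
By (b), $\cJ_k(N)$ contains $\Sk_k(X)$, together with every morphism from an object of $\Sk_k(X)$ to an object $W$ of $\cJ_k(N)$. The comma category $\Sk_k(X)/W$ is therefore the full subcategory of $N/\cK/W$ on the thin objects which are $k$-connected over $X$. It lies between $\Sk_k(W)$ and $\Sk_{k-1}(W)$, so it is contractible by Lemma \ref{lem:skeleta}. Hence $B\cJ_k(N)\simeq B\Sk_k(X)\simeq*$.
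\end{proof}

\subsection{Raising the connectivity}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
The category $\cK$ is the increasing union of the $\cK_k$ as $k\to-\infty$. So it suffices to compare $\cK_{k+1}$ with $\cK_k$ for $k<m$. Let $\cK'_k\subset\cK_k$ have the same objects, and those morphisms $W\colon N\cob N'$ for which $N'\to W$ is $k$-connected. Then
\[
\cK_{k+1}\subset\cK'_k\subset\cK_k .
\]

Consider the first inclusion. If $N'$ is $(k+1)$-connected over $X$, then $N'\to W$ is $k$-connected exactly when $W$ is $(k+1)$-connected over $X$. So the comma category under $N\in\cK'_k$ is $\cJ_{k+1}(N)$. It is contractible by Lemma \ref{lem:J}.

For the second inclusion, take the comma category over $N\in\cK_k$. Reversing cobordisms identifies its opposite with the subcategory $\mathcal E\subset N/\cK_k$ which has all the objects, and those morphisms $W\to W\cup C$ for which $N_W\to C$ is $k$-connected. By (b), every $U\in\Sk_k(X)$ lies in $\mathcal E$. By (b) and (c), a morphism of $N/\cK$ from such a $U$ to an object $W$ of $\mathcal E$ lies in $\mathcal E$ exactly when it is $k$-connected. Thus $\Sk'_k(X)$ is a full subcategory of $\mathcal E$, and its comma category over $W$ is $\Sk'_k(W)$. By Lemma \ref{lem:skeleta}, $B\mathcal E\simeq B\Sk'_k(X)\simeq*$.

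Quillen's Theorem A now applies to both inclusions.
\end{proof}

\section{Homology with tensor coefficients}\label{sec:match}

For $x,y\in X$, set $\omega_{x,y}=B(Dx_!S,Dy_!S)$. This is a Thom spectrum over the space of paths $p$ from $x$ to $y$, with fiber $\nu_x^{-1}\wedge\nu_{p(1/2)}\wedge\nu_y^{-1}$.

A linear cobordism $W$ determines a symmetric form
\[
\phi_W\in\Oinf B(E_W/E_{\partial W},E_W/E_{\partial W})^{h\ZZ_2}=\Oinf B(DE_W,DE_W)^{h\ZZ_2}.
\]
Evaluating it on cells and restricting to $V_W$ gives the {\it intersection pairing}
\[
\lambda_W\colon V_{W,x}\wedge V_{W,y}\to\omega_{x,y},
\]
a $\ZZ_2$-equivariant map over $X\times X$. Suppose that $W'$ is obtained by gluing cobordisms to the ends of $W$. The collapse $E_{W'}/E_{\partial W'}\to E_W/E_{\partial W}$ is dual to the inclusion and carries $\phi_{W'}$ to $\phi_W$. Thus $\lambda_W$ is natural with respect to gluing at either end.

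A {\it matching} of a finite set is a partition into subsets with two elements.

\begin{prop}\label{prop:match}
Let $N\in\cL_m$ and $x_1,\dots,x_r\in X$. The intersection pairing induces an equivalence
\[
\colim_{W\in N/\cL_m}\ \bigwedge_{a=1}^rV_{W,x_a}\ \longrightarrow\ \bigoplus_\mu\ \bigwedge_{\{a,b\}\in\mu}\omega_{x_a,x_b},
\]
where $\mu$ runs over the matchings of $\{1,\dots,r\}$.
\end{prop}

\begin{proof}
Fix $k\ge1$. Let $T$ be a finite sum of $(-k)$-cells, and let $K=E_N\oplus T$, with $\epsilon$ equal to zero on $T$. A map $K\to E_W$ under $E_N$ and over $S$ is a map $T\to V_W$. Proposition \ref{prop:surgery} thus gives a map
\[
\Map(T,V_W)\to\Th(K),
\]
natural in $T$ and $W$, whose fiber over $U$ is $\Emb(U,W)$. Such a $U$ is thin, because $DT$ is $(d+k)$-connective. By (b) of \S\ref{sec:D}, the colimit of $\Emb(U,W)$ over $W\in N/\cL_m$ is $B\cJ_m(N_U)$. This is contractible by Lemma \ref{lem:J}. The retraction $K\to E_N$ gives the torsor $\Th(K)$ a natural basepoint. We obtain an equivalence, natural in $T$,
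\begin{equation}\label{eqn:scan}
\colim_{W\in N/\cL_m}\Map(T,V_W)\ \simeq\ \Oinf\sq(DT).
\end{equation}
By the description of the surgery equivalence, the bilinear form underlying the image of $t\colon T\to V_W$ is the pushforward of $\phi_W$ to $DT$. In other words, it is $\lambda_W(t,t)$.

Now take $T=\bigoplus_aT_a$ with $T_a=x_{a!}S^{-k}$. Apply $\Sinf$ to \eqref{eqn:scan} and pass to the cross effect in $T_1,\dots,T_r$. On the left we get
\[
\colim_W\ \bigwedge_a\Sigma^\infty\Oinf\Sigma^kV_{W,x_a}.
\]
The counits give an $(r+1)k$-connected map from this to the $rk$-fold suspension of the source in the statement.

On the right, $\sq(DT)=\bigoplus_eG_e$, where $e$ runs over the subsets with one or two elements,
\[
G_{\{a\}}=\sq(DT_a),\qquad G_{\{a,b\}}=\Sigma^{2k}\omega_{x_a,x_b}.
\]
Each $G_e$ is $2k$-connective. The cross effect is the sum of the spectra $\bigwedge_{e\in\mu}\Sigma^\infty\Oinf G_e$ over all collections $\mu$ which cover $\{1,\dots,r\}$. A cover which is not a matching has at least $(r+1)/2$ members. So projecting to the matchings and applying the counits gives an $(r+1)k$-connected map to the $rk$-fold suspension of the target in the statement.

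The resulting square commutes, because on the summand $\mu$ both composites are induced by $(t_a)\mapsto\bigwedge_{\{a,b\}\in\mu}\lambda_W(t_a,t_b)$. Hence the map in the statement is $k$-connected for every $k$.
\end{proof}

For a finitely supported sequence $\alpha=(\alpha_3,\alpha_4,\dots)$ of nonnegative integers, put $F_\alpha(V)=\bigwedge_n\Sym^{\alpha_n}F_n(V)$. Let $T_\alpha$ be the sum of the $T_\Gamma$ over the isomorphism classes of graphs with $\alpha_n$ vertices of valence $n$ for each $n$.

\begin{cor}\label{cor:graphs}
The functor $N\mapsto\colim_{W\in N/\cL_m}F_\alpha(V_W)$ on $\cL_m^{\mathrm{op}}$ is constant with value $T_\alpha$.
\end{cor}

\begin{proof}
Fix a set $A$ of vertices, $\alpha_n$ of which carry $n$ half-edges. Let $G=\prod_n\Sigma_n\wr\Sigma_{\alpha_n}$ be its symmetry group, and let $|a|$ be the valence of $a\in A$. Then
\[
F_\alpha(V)=\Bigl(\colim_{x\in X^A}\ \bigwedge_{a\in A}\nu_{x_a}\wedge C_{|a|}\wedge V_{x_a}^{\wedge|a|}\Bigr)_{hG}.
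\]
The equivalence of Proposition \ref{prop:match} is natural in $N$ and in the points of $X$, and it is equivariant for permutations. So we may apply it inside this formula. A matching of the half-edges is a graph $\Gamma$. Its $G$-orbit is its isomorphism class, and its stabilizer is $\mathrm{Aut}(\Gamma)$. A point of $X^A$ together with a path for each edge is a map $\Gamma\to X$, and the spherical fibrations combine to give $\nu_\Gamma$.
\end{proof}

\section{Proofs of Theorems \ref{A}, \ref{B} and \ref{C}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{thm:connected}, $Z$ is the fiber of $B\cP_m\to B\cL_m$ over some point $b$. Set
\[
\cL'=\cL_m\times_{B\cL_m}\{b\},\qquad\cP'=\cP_m\times_{B\cL_m}\{b\},
\]
and let $f\colon\cP'\to\cL'$ be induced by linearization. Then $B\cL'\simeq*$ and $B\cP'\simeq Z$. The functor $\cL'\to\cL_m$ induces equivalences on categories under an object, so Corollary \ref{cor:graphs} holds for $\cL'$.

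\smallskip\noindent{\it Step 1: the fibers of $f$.} Let $W\colon fN\cob fN'$ be a morphism of $\cL'$. By Theorem \ref{thm:tower}(ii) and the Hurewicz theorem, the fiber of $\cP'(N,N')\to\cL'(fN,fN')$ over $W$ is $\Phi(W)$. By \eqref{eqn:conn}, the spectra $F_n(V_W)$ are $(3m-d)$-connective, and their connectivities tend to infinity uniformly in $W$. Since $d\ge7$, we have $3m-d\ge1$. Hence $\Phi(W)$ is connected.

An object in dimension $d$ is an endomorphism of the empty object in dimension $d-1$. So Theorem \ref{thm:tower} in dimension $d-1$ shows in the same way that $f$ is essentially surjective. Every zigzag in $\cL'$ between objects in the image of $f$ therefore lifts, and $Z$ is connected.

\smallskip\noindent{\it Step 2: a filtration.} Write $\mathbf R(N,N')=\Sinf\cP'(N,N')$. Then
\[
\mathbf R(N,N')=\colim_{W\in\cL'(fN,fN')}\Sinf\Phi(W).
\]
Define functors on $\cL'^{\,\mathrm{op}}\times\cL'$ by
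\[
G_\alpha(N,N')=\colim_{W\in\cL'(N,N')}F_\alpha(V_W).
\]
For $\alpha\ne0$ their values are $1$-connective. Given $r$, choose $s$ so large that $\Phi\to\Phi_s$ is always $r$-connected, and choose $a\ge r$. By Theorem \ref{thm:tower}(i) and Lemma \ref{lem:filtration}, $\mathbf R$ has a finite filtration as a functor on $\cP'^{\,\mathrm{op}}\times\cP'$. Its quotients are $r$-connective error terms and the restrictions of those $G_\alpha$ for which all $\alpha_n<a$ and $\alpha_n=0$ for $n>s$.

Let $Y\colon\cP'^{\,\mathrm{op}}\to\Sp$ have connective values, and let $f_!Y$ be its left Kan extension to $\cL'^{\,\mathrm{op}}$. Write $\wedge_{\cP'}$ and $\wedge_{\cL'}$ for the coends over the second variable. Then $Y=\mathbf R\wedge_{\cP'}Y$ inherits a finite filtration. Its quotients are $r$-connective error terms and the functors
\begin{equation}\label{eqn:quotients}
f^*(G_\alpha\wedge_{\cL'}f_!Y).
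\end{equation}
The top quotient, for $\alpha=0$, is the unit $Y\to f^*f_!Y$.

\smallskip\noindent{\it Step 3: local constancy.} Call a spectrum-valued functor {\it $t$-constant} if it takes every morphism to a $t$-connected map. This property is closed under extensions, and it holds for functors with $(t+1)$-connective values. By Step 1, a functor on $\cL'^{\,\mathrm{op}}$ is $t$-constant if and only if its restriction along $f$ is.

Suppose that $Y$ inverts all morphisms. We show by induction that $f_!Y$ is $t$-constant for every $t$. This holds for $t=-1$. If it holds for $t$, then the truncation $\tau_{<t}f_!Y$ inverts all morphisms. It is constant, since $\cL'$ is contractible. By Corollary \ref{cor:graphs}, $G_\alpha\wedge_{\cL'}\tau_{<t}f_!Y$ is constant as well. For $\alpha\ne0$, the values of $G_\alpha\wedge_{\cL'}\tau_{\ge t}f_!Y$ are $(t+1)$-connective. So the quotients \eqref{eqn:quotients} with $\alpha\ne0$ are $t$-constant. Taking $r>t$, we find that the fiber $Y_1$ of $Y\to f^*f_!Y$ is $t$-constant. Now $f^*f_!Y$ is an extension of $\Sigma Y_1$ by $Y$, so it is $(t+1)$-constant. This completes the induction.

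Thus $f_!Y$ is constant. Its value is $\colim f_!Y=\colim Y$.

\smallskip\noindent{\it Step 4: conclusion.} Choose $N_0\in\cP'$, and let $Y(N)$ be $\Sinf$ of the space of paths from $N$ to $N_0$ in $Z=B\cP'$. Then $\colim Y=S$, so $f_!Y$ is the constant functor $S$. By Corollary \ref{cor:graphs}, the quotient \eqref{eqn:quotients} is $T_\alpha$. Evaluating at $N_0$, we obtain a filtration of $\Sinf\Omega Z$ whose quotients are the $T_\alpha$ and $r$-connective error terms. If $s$ and $a$ are large enough, all of the finitely many graphs for which \eqref{eqn:bottom} is less than $r$ occur. Splitting each $T_\alpha$ into its summands gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A nonempty graph has $v\ge1$ and $e-v\ge1$, so $T_\Gamma$ is $(d-1)$-connective by \eqref{eqn:bottom}. In the filtration just constructed, the empty graph corresponds to the augmentation $\Sinf\Omega Z\to S$. Hence the reduced homology of $\Omega Z$ vanishes below degree $d-1$. Since a loop space has abelian fundamental group, the Hurewicz theorem shows that $\Omega Z$ is $(d-2)$-connected. As $Z$ is connected, it is $(d-1)$-connected. This holds for every fiber of $\sigma$.
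\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Graphs with $e-v\ge2$ contribute only in degrees $\ge 2d-3>d$. There are three graphs with $e-v=1$: the figure eight, the theta graph and the dumbbell. Their automorphism groups have orders $8$, $12$ and $8$, and each acts faithfully on $H^1(\Gamma;\ZZ_p)=\ZZ_p^2$ for odd $p$. The components of $\Map(\Gamma,B\ZZ_p)$ are indexed by this group, and they are rationally acyclic. A nontrivial automorphism fixes at most $p$ of them.

We have $C_3\simeq S^0$ and $C_4\simeq S^{-1}\vee S^{-1}$. Averaging traces, we find that the rational homology of $T_\Gamma$ has dimension $2p^2/8+O(p)$ for the figure eight, where it lies in degree $d-1$. For the other two graphs it lies in degree $d$, and it has dimensions $p^2/12+O(p)$ and $p^2/8+O(p)$. By Theorem \ref{B},
\[
\dim H_{d-1}(\Omega Z;\QQ)\ \ge\ \Bigl(\frac14-\frac1{12}-\frac18\Bigr)p^2-O(p)=\frac{p^2}{24}-O(p).
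\]
By Theorem \ref{A} and the Hurewicz theorem, this homology group is $\pi_d(Z)\otimes\QQ$.
\end{proof}

\appendix
\section{The vertex spectra}

\begin{prop}\label{prop:vertex}
For $n\ge2$, the underlying spectrum of $C_{n+1}$ is a wedge of $(n-1)!$ copies of $S^{2-n}$.
\end{prop}

\begin{proof}
The layers of degree $n+1$ in \eqref{eqn:square} give a fiber sequence of coefficients
\[
k_{n+1}\to C_{n+1}\to(\Sigma_{n+1})_+\wedge_{\Sigma_n}k_n .
\]
Since $R_nj=P_n(\mathrm{id})$, the spectrum $\Sigma^{-1}k_n$ is the $n$-th derivative of the identity. By \cite{Johnson}, $k_n$ is therefore a wedge of $(n-1)!$ copies of $S^{2-n}$. The homology of $C_{n+1}$ is concentrated in two degrees, and it fits into an exact sequence
\[
0\to H_{2-n}(C_{n+1})\to\ZZ^{(n+1)(n-1)!}\to\ZZ^{n!}\xrightarrow{\ u\ }H_{1-n}(C_{n+1})\to0 .
\]
It suffices to show that $u=0$. For then the homology is free of rank $(n-1)!$ and lies in degree $2-n$.

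Let $Y$ be a wedge of $n+1$ copies of $S^a$, with $a$ large, and let $x_0,\dots,x_n$ be the inclusions. Write $P_iY=P_i(\mathrm{id})(Y)$. Collapsing one sphere at a time gives $n+1$ commuting idempotents of $Y$. For a functor to abelian groups, their common kernel is a natural summand, which we call the {\it multilinear part}. Put $t=(n+1)(a-1)+2$. Then $u$ is the multilinear part of
\[
H_t(P_nY,Y)\to H_t(P_{n-1}Y,Y).
\]
The pair $(P_nY,Y)$ is $(t-1)$-connected, so the source is $\pi_t(P_nY,Y)$. For $i\le n$, the multilinear part of $\pi_*(P_iY)$ vanishes, since $P_i$ is $n$-excisive. So for $i=n-1$ and $i=n$, the boundary map identifies the multilinear part of $\pi_t(P_iY,Y)$ with that of $\pi_{t-1}(Y)$.

By Hilton's theorem \cite{Hilton} and the Jacobi identity, the latter group is generated by Whitehead products $[x_l,w]$, where $w$ is a product involving each of the other $n$ spheres once. As $P_{n-1}$ has trivial $n$-th cross effect, $w$ is the boundary of a class $\tilde w\in\pi_*(P_{n-1}Y,Y)$. Up to sign, $[x_l,w]$ then corresponds to the multilinear component of the relative Whitehead product $[x_l,\tilde w]$. The Hurewicz image of this product is zero, because collapsing $Y$ sends $x_l$ to zero. Hence $u=0$.
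\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~Ahearn and N.~Kuhn, {\it Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. {\bf 2} (2002).

\bibitem{BM} A.~Berglund and I.~Madsen, {\it Rational homotopy theory of automorphisms of manifolds}, Acta Math. {\bf 224} (2020).

\bibitem{BHKK} A.~Bianchi, K.~Hilman, D.~Kirstein and C.~Kremer, {\it Poincar\'e duality pairs of $\infty$-categories}, arXiv:2510.20646.

\bibitem{CDH2} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus and W.~Steimle, {\it Hermitian K-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem{DV} A.~Djament and C.~Vespa, {\it Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 43} (2010).

\bibitem{GMTW} S.~Galatius, I.~Madsen, U.~Tillmann and M.~Weiss, {\it The homotopy type of the cobordism category}, Acta Math. {\bf 202} (2009).

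\bibitem{GRW} S.~Galatius and O.~Randal-Williams, {\it Stable moduli spaces of high-dimensional manifolds}, Acta Math. {\bf 212} (2014).

\bibitem{G2} T.~Goodwillie, {\it Calculus II: Analytic functors}, $K$-Theory {\bf 5} (1992).

\bibitem{G3} T.~Goodwillie, {\it Calculus III: Taylor series}, Geom. Topol. {\bf 7} (2003).

\bibitem{GK} T.~Goodwillie and J.~R.~Klein, {\it Multiple disjunction for spaces of Poincar\'e embeddings}, J. Topol. {\bf 1} (2008).

\bibitem{HV} J.-C.~Hausmann and P.~Vogel, {\it Geometry on Poincar\'e spaces}, Mathematical Notes 41, Princeton University Press, 1993.

\bibitem{HS} F.~Hebestreit and W.~Steimle, {\it Stable moduli spaces of hermitian forms}, arXiv:2103.13911.

\bibitem{Heuts} G.~Heuts, {\it Goodwillie approximations to higher categories}, Mem. Amer. Math. Soc. {\bf 272} (2021).

\bibitem{Hilton} P.~J.~Hilton, {\it On the homotopy groups of the union of spheres}, J. London Math. Soc. {\bf 30} (1955).

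\bibitem{IO} K.~Igusa and K.~Orr, {\it Links, pictures and the homology of nilpotent groups}, Topology {\bf 40} (2001).

\bibitem{Johnson} B.~Johnson, {\it The derivatives of homotopy theory}, Trans. Amer. Math. Soc. {\bf 347} (1995).

\bibitem{Jones} L.~Jones, {\it Patch spaces: a geometric representation for Poincar\'e spaces}, Ann. of Math. {\bf 97} (1973).

\bibitem{Kirstein} D.~Kirstein, {\it The signature as a map of cobordism categories}, lecture abstract, Mainz, April 2026.

\bibitem{Kdual} J.~R.~Klein, {\it The dualizing spectrum of a topological group}, Math. Ann. {\bf 319} (2001).

\bibitem{Klein} J.~R.~Klein, {\it Non-simply connected Poincar\'e surgery}, arXiv:2610.21100.

\bibitem{Kontsevich} M.~Kontsevich, {\it Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.

\bibitem{KRW} A.~Kupers and O.~Randal-Williams, {\it On the cohomology of Torelli groups}, Forum Math. Pi {\bf 8} (2020).

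\bibitem{Levitt} N.~Levitt, {\it Poincar\'e duality cobordism}, Ann. of Math. {\bf 96} (1972).

\bibitem{HTT} J.~Lurie, {\it Higher topos theory}, Ann. of Math. Studies 170, Princeton University Press, 2009.

\bibitem{HA} J.~Lurie, {\it Higher algebra}, 2017.

\bibitem{Picot} A.~Picot, {\it The homotopy type of the Poincar\'e cobordism category for surfaces}, arXiv:2510.07659.

\bibitem{Quillen} D.~Quillen, {\it Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem{Quinn} F.~Quinn, {\it Surgery on Poincar\'e and normal spaces}, Bull. Amer. Math. Soc. {\bf 78} (1972).

\bibitem{WallFin} C.~T.~C.~Wall, {\it Finiteness conditions for CW-complexes}, I, Ann. of Math. {\bf 81} (1965); II, Proc. Roy. Soc. Ser. A {\bf 295} (1966).

\bibitem{WallPD} C.~T.~C.~Wall, {\it Poincar\'e complexes I}, Ann. of Math. {\bf 86} (1967).

\bibitem{WW} M.~Weiss and B.~Williams, {\it Automorphisms of manifolds and algebraic $K$-theory: Part III}, Mem. Amer. Math. Soc. {\bf 231} (2014).

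\end{thebibliography}
\end{document}
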